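\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mc}{\mathcal}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wf}{\operatorname{wf}}
\newcommand{\wdist}{\operatorname{wd}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

\title[A symmetric space far from an unconditional one]{Beyond the square root: the weak distance between a symmetric and an unconditional space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two $n$-dimensional spaces with symmetric bases are at Banach--Mazur distance $O(\sqrt n)$. We show that this estimate breaks down as soon as one of the bases is merely unconditional, and that it does so even for the weak distance.

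More precisely, we construct $n$-dimensional spaces $X$ with a $1$-symmetric basis and $Y$ with a $1$-unconditional basis such that, up to logarithmic factors:

(1) in one example, $|\tr(TS)|\leq n^{41/83}\|T\|\|S\|$ for all $S\colon X\to Y$ and $T\colon Y\to X$, so the weak distance between $X$ and $Y$ is at least $n^{42/83}$;

(2) in another, the Banach--Mazur distance between $X$ and $Y$ is at least $n^{22/43}$.
\end{abstract}

\maketitle

\section{Introduction}

For real $n$-dimensional normed spaces $X$ and $Y$, the \emph{Banach--Mazur distance} and the \emph{weak factorization constant} (see \cite{TJ84}) are
\begin{align*}
d(X,Y)&=\inf\big\{\|S\|\|S^{-1}\|:S\colon X\to Y\text{ is invertible}\big\},\\
\wf(X,Y)&=\inf\bigg\{\int\|T_\omega\|\|S_\omega\|\,d\omega:\int T_\omega S_\omega\,d\omega=\mathrm{Id}_X\bigg\},
\end{align*}
where $S_\omega\colon X\to Y$ and $T_\omega\colon Y\to X$ are measurable families over an arbitrary measure space. The \emph{weak distance} $\wdist(X,Y)$ is the larger of $\wf(X,Y)$ and $\wf(Y,X)$. We have $\wdist(X,Y)\leq d(X,Y)\leq n$, and Gluskin \cite{Gl} proved that $d(X,Y)$ can be of order $n$. For spaces with many symmetries the picture is different, as the following theorem of Tomczak-Jaegermann \cite{TJ83} shows.

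\begin{thm}\label{TJ}
There is an absolute constant $C$ such that $d(X,Y)\leq C\sqrt n$ whenever both $X$ and $Y$ have $1$-symmetric bases.
\end{thm}

Two problems about the scope of the bound $\sqrt n$ date from the 1980s. The first concerns spaces with $1$-unconditional bases. Lindenstrauss and Szankowski \cite{LS86} proved for them that $d(X,Y)\leq n^{\gamma+o(1)}$ with some $\gamma\in[1/2,2/3]$, and the right order has been conjectured to be close to $\sqrt n$ (see \cite{GM}, and \cite[Section 8]{LaS} for a recent account). The second goes back to \cite{TJ84} and asks whether $\wdist(X,Y)\leq C\sqrt n$ for all spaces. Gluskin's random spaces do satisfy this inequality. General upper bounds of the form $n^{1-c}$ begin with Rudelson \cite{Ru}; see also \cite{ALPSW} and \cite{W}.

\smallskip
We consider a statement which is weaker than both conjectures: \emph{the weak distance between a space with a $1$-symmetric basis and a space with a $1$-unconditional basis is at most $n^{1/2+o(1)}$.} Our main result is that this is already false.

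\begin{thm}\label{weak}
There is an absolute constant $C$ with the following property. For every $n\geq3$ there are $n$-dimensional spaces $X$ with a $1$-symmetric basis and $Y$ with a $1$-unconditional basis such that
\[ |\tr(TS)|\leq Cn^{41/83}(\log n)^C\|T\|\|S\| \]
for all $S\colon X\to Y$ and $T\colon Y\to X$. Consequently,
\[ \min\big\{\wf(X,Y),\wf(Y,X)\big\}\geq\frac{n^{42/83}}{C(\log n)^C}. \]
\end{thm}

The second inequality follows from the first by taking traces. By trace duality, the first one says that the projective and injective norms on $X^*\otimes Y$ differ by a factor of at most $n^{41/83+o(1)}$. Thus the tensor norm ratio studied in \cite{ALPSW} can be polynomially smaller than $\sqrt n$ for a pair of Banach lattices.

For the Banach--Mazur distance, a simpler pair gives a better exponent.

\begin{thm}\label{BM}
There is an absolute constant $C$ such that for every $n\geq3$ there are $n$-dimensional spaces $X$ with a $1$-symmetric basis and $Y$ with a $1$-unconditional basis satisfying
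\[ d(X,Y)\geq\frac{n^{22/43}}{C(\log n)^C}. \]
\end{thm}

We do not claim that either exponent is optimal.

\smallskip
In Section \ref{spaces} we define the spaces. The norm of $X$ is the maximum of three or five weighted sums of largest coordinates. The norm of $Y^*$ is the largest $\ell_1$-sum over a block, where the blocks come from $O(\log^2n)$ partitions of the coordinates.

\smallskip
In Section \ref{testing} we test an arbitrary pair of operators against these norms. Three features of the partitions are used:
\begin{itemize}\setlength\itemsep{0.1cm}
\item[(a)] There are few of them, so a random set of the right density meets every block in few points. Also, if the columns of an operator are concentrated on blocks, a single partition accounts for a sizeable part of this concentration.
\item[(b)] No set is concentrated with respect to all of them.
\item[(c)] They change slowly, so every degree of concentration between the two extremes occurs for one of them.
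\end{itemize}
Expanding $\tr(TS)$ entrywise and applying Khintchine's inequality is a familiar step in work on the uniqueness of unconditional bases (see e.g. \cite{BCLT}). Reducing distance estimates to piecewise linear problems about exponents goes back to Lindenstrauss and Szankowski \cite{LS86,LS87}.

\smallskip
In Section \ref{stairs} we choose the parameters and prove the two theorems.

\smallskip
In Section \ref{questions} we list some problems left open.

\section{The two spaces}\label{spaces}

Throughout, $(\kappa,\nu)$ is one of the pairs $(16,27)$ and $(34,49)$, $q$ is a large power of $2$, and
\[ b=q^\kappa,\qquad a=q^\nu,\qquad n=ab=2^m,\qquad \Om=\{0,1\}^m. \]
Both spaces live on $\RR^\Om$. Other dimensions will be obtained by deleting coordinates.

\begin{notation}
For positive quantities, $u\lesssim v$ means $u\leq m^Cv$ with an absolute constant $C$. For real numbers, $u\preceq v$ means $q^u\lesssim q^v$, that is, $u\leq v+C\log_qm$. The indicator of a set $H$ is $\chi_H$, and $\pi(j)$ is the block of a partition $\pi$ containing $j$.
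\end{notation}

\subsection{Slowly changing partitions}
We use the rearrangeability theorem of Bene\v{s} \cite{Be} in the following form: every permutation of $\{0,1\}^m$ is a product of $2m-1$ permutations, each of which can change only one coordinate (the same one for all points). The probabilistic part of the next proof is the usual existence argument for dispersers and extractors (see e.g. \cite{RT}).

\begin{lem}\label{partitions}
There are partitions $\pi_1,\dots,\pi_R$ of $\Om$ into $a$ blocks of size $b$, with $R\leq4m^2$, such that:
\begin{itemize}\setlength\itemsep{0.1cm}
\item[(a)] If $|s-s'|=1$, then each block of $\pi_s$ meets at most two blocks of $\pi_{s'}$.
\item[(b)] For every $F\subseteq\Om$, at least half of the points $j\in F$ satisfy
\[ \min_s|F\cap\pi_s(j)|\leq16\max\{1,|F|/a\}. \]
\end{itemize}
\end{lem}

\begin{proof}
Let $\pi$ be the partition of $\Om$ according to the first $\log_2a$ coordinates, and let $\omega_1,\dots,\omega_{2m}$ be independent uniformly random permutations of $\Om$. For $k\geq1$ put $u=u(k)=\lfloor\min\{k/8,a/16\}\rfloor$. The probability that a given $k$-element set is covered by $u$ blocks of $\omega_l(\pi)$ is zero if $u=0$. Otherwise it is at most
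\[ \binom au\Big(\frac ua\Big)^k\leq e^u\Big(\frac ua\Big)^{k-u}\leq e^{k/8}16^{-7k/8}\leq2^{-k}. \]
The probability that this happens for all $l$ is at most $n^{-2k}$. Since $\sum_{k\geq1}n^kn^{-2k}<1$, we can fix the $\omega_l$ so that no non-empty set $G$ is covered by $u(|G|)$ blocks in each of the partitions $\omega_l(\pi)$.

These partitions satisfy (b). Indeed, let $G$ be the set of points of $F$ violating the inequality, and suppose that $|G|>|F|/2$. In each partition, $G$ is covered by blocks containing more than $16\max\{1,|F|/a\}$ points of $F$. The number of these blocks is less than
\[ \min\{|F|,a\}/16\leq\min\{|G|/8,a/16\}, \]
a contradiction.

Inserting further partitions preserves (b). Write $\omega_l^{-1}\omega_{l+1}=\theta_1\cdots\theta_{2m-1}$ as in Bene\v{s}' theorem, and pass from $\omega_l(\pi)$ to $\omega_{l+1}(\pi)$ through the partitions $\omega_l\theta_1\cdots\theta_s(\pi)$. Each $\theta_s^{\pm1}$ maps every block of $\pi$ into a union of two blocks of $\pi$, which gives (a). We have used $(2m-1)^2+1$ partitions.
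\end{proof}

\subsection{The unconditional space}
Let $\mc F$ be the family of all blocks of $\pi_1,\dots,\pi_R$, and define $Y$ through its dual norm:
\[ \|\varphi\|_{Y^*}=\max_{B\in\mc F}\sum_{j\in B}|\varphi(j)|. \]
So $Y^*$ is a finite-dimensional combinatorial space (see \cite[Section 2]{BFJP} for these spaces and their dual balls). The unit vectors form a normalized $1$-unconditional basis of $Y$, and
\begin{equation}\label{Ynorm}
\|\chi_B\|_Y\leq1\quad(B\in\mc F),\qquad
\|\chi_F\|_Y\geq\frac{|F|}{\max_{B\in\mc F}|F\cap B|}\quad(\emptyset\ne F\subseteq\Om).
\end{equation}

\subsection{The symmetric space}
Let $\mc C$ be a finite set of pairs $(z,w)$ of integers with $0<w\leq z\leq\kappa+\nu$, one of which has $w=z$. Writing $(x^*_l)$ for the non-increasing rearrangement of $|x|$, we put
\[ \|x\|_X=\max_{(z,w)\in\mc C}\;q^{w-z}\sum_{l\leq q^z}x_l^*. \]
The unit vectors form a normalized $1$-symmetric basis of $X$. For $\rho\in\RR$ let
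\[ h(\rho)=\max_{(z,w)\in\mc C}\big(w+\min\{\rho-z,0\}\big),\qquad
g(\rho)=h(\rho)-\frac\rho2,\qquad \psi(q^\rho)=q^{h(\rho)}. \]
The graph of $h$ is a staircase with slopes $1$ and $0$. Hence $\psi(k)$ and $k/\psi(k)$ are non-decreasing on $(0,\infty)$. For $H\neq\emptyset$ we have
\begin{equation}\label{Xnorm}
\|\chi_H\|_X=\psi(|H|),\qquad \|\chi_H\|_{X^*}\geq\frac{|H|}{\psi(|H|)}.
\end{equation}

\section{Testing a pair of operators}\label{testing}

In this section $S\colon X\to Y$ and $T\colon Y\to X$ have norm one. The letter $i$ denotes a coordinate of $X$, and $j$ a coordinate of $Y$. All entries $T_{ij}$ and $S_{ji}$ have modulus at most $1$. We will apply the following to $S$, $T$, and their adjoints.

\begin{fact}\label{Kh}
Let $Z$ and $Z'$ be $\RR^\Om$ equipped with $1$-unconditional norms, let $U\colon Z\to Z'$ have norm one, and let $H\subseteq\Om$. Then
\[ \bigg\|\bigg(\Big(\sum_{l\in H}U_{kl}^2\Big)^{1/2}\bigg)_{k\in\Om}\bigg\|_{Z'}\leq\sqrt2\,\|\chi_H\|_Z. \]
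\end{fact}

\begin{proof}
Let $\varepsilon_l$ be independent random signs. By Khintchine's inequality, the vector on the left is dominated coordinatewise by $\sqrt2\,\mathbb E|U(\sum_{l\in H}\varepsilon_le_l)|$. Now use the triangle inequality in $Z'$.
\end{proof}

\subsection{Common patterns}

\begin{df}
A \emph{pattern} consists of a non-empty set $I\subseteq\Om$, sets $V_i\subseteq\Om$ $(i\in I)$ of a common size $D\geq1$, and numbers $\lambda,\mu>0$ such that
\[ |T_{ij}|\geq\lambda\quad\text{and}\quad|S_{ji}|\geq\mu\qquad(i\in I,\ j\in V_i). \]
Its set of \emph{edges} is $E=\{(i,j):i\in I,\ j\in V_i\}$, and we write $V=\bigcup_{i\in I}V_i$.
\end{df}

\begin{lem}\label{pattern}
Assume that $\gamma\geq1/n$ and that $\sum_j|T_{ij}S_{ji}|\geq\gamma$ for every $i$ in a non-empty set $I_0$. Then there is a pattern with $|I|\gtrsim|I_0|$ and $\lambda\mu D\gtrsim\gamma$.
\end{lem}

\begin{proof}
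Fix $i\in I_0$. The terms in which one of the two entries has modulus below $n^{-3}$ contribute at most $n^{-2}\leq\gamma/2$. Split the other terms into $O(m^2)$ classes according to the dyadic sizes $\lambda$ and $\mu$ of the entries. One class contributes $\gtrsim\gamma$. Discarding at most half of it, we obtain a set $V_i$ whose size $D$ is a power of $2$, with $\lambda\mu D\gtrsim\gamma$. There are $O(m^3)$ possible triples $(\lambda,\mu,D)$, and we let $I$ consist of the indices with the most frequent one.
\end{proof}

Fix a pattern. Nothing is assumed about the distribution of its edges among the coordinates of $Y$; in particular, $V$ may be small.

\subsection{Random transversals}

\begin{lem}\label{sample}
Assume that $1\leq K\leq n$ and that $|V\cap B|\leq K$ for every $B\in\mc F$. Put $k=|I|\min\{1,D/K\}$. Then
\[ \frac1\mu\gtrsim\max\{1,D/K\}^{1/2}\,\frac{k}{\psi(k)}. \]
\end{lem}

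\begin{proof}
Let $A\subseteq V$ contain each point independently with probability $1/K$. For a block $B$ we have $\mathbb P(|A\cap B|\geq4m)\leq1/(4m)!\leq n^{-4}$. There are at most $n^2$ blocks, so $\|\chi_A\|_{Y^*}\leq4m$ outside an event of probability at most $n^{-2}$.

Let $H=\{i\in I:|V_i\cap A|>D/(2K)\}$. By the Paley--Zygmund inequality, each $i\in I$ belongs to $H$ with probability at least $\frac18\min\{1,D/K\}$. Hence $\mathbb E|H|\geq k/8$. The exceptional event contributes at most $|I|/n^2\leq k/16$ to this expectation, so we can fix $A$ with $\|\chi_A\|_{Y^*}\leq4m$ and $|H|\geq k/16$. Fact \ref{Kh}, applied to $S^*$ and $A$, gives
\[ \mu\max\{1,D/(2K)\}^{1/2}\,\|\chi_H\|_{X^*}\leq4\sqrt2\,m. \]
It remains to use \eqref{Xnorm}.
\end{proof}

\subsection{Moving along the partitions}
We pass to exponents. Put
\begin{gather*}
\alpha=\log_q|I|,\qquad \sigma=\log_qD,\qquad \Gamma=\log_q\big(\lambda\mu|E|\big),\\
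t=\alpha+\sigma-\nu,\qquad \tau=\min\{\alpha,t\},\qquad \beta=\min\{\alpha,\,t+\nu-\kappa\}.
\end{gather*}
Thus $q^t=|E|/a$ is the average number of edges ending in a block. We want to push $\Gamma$ below $(\kappa+\nu)/2=\log_q\sqrt n$.

\begin{prop}\label{main}
There is $r\in[t-\kappa,t]$ such that, for every $\rho\in\{r\}\cup[r,\tau]$,
\begin{gather}
\log_q(1/\lambda)\succeq\frac t2+g(\rho),\tag{T}\\
\Gamma\preceq\frac{\kappa+\nu}2+g(\beta)-g(\rho),\tag{A}
\end{gather}
and, in addition,
\[ \Gamma\preceq\alpha+\frac{t-r}2-h(r).\tag{B} \]
Here $[r,\tau]$ is empty if $r>\tau$.
\end{prop}

\begin{proof}
For an edge $e=(i,j)$ let
\[ J_s(e)=|V_i\cap\pi_s(j)|\in[1,b],\qquad J^*(e)=\max_sJ_s(e). \]
We claim that some edge $e$ has all of the following properties:
\begin{itemize}\setlength\itemsep{0.1cm}
\item[(i)] $1/\lambda\gtrsim J_s(e)^{1/2}\,\psi\big(q^t/J_s(e)\big)$ for every $s$.
\item[(ii)] $J_{s'}(e)\geq J_s(e)/(40R)$ whenever $|s-s'|=1$.
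\item[(iii)] $1/\mu\geq D/(10J^*(e))$.
\item[(iv)] $\min_sJ_s(e)\leq16\max\{1,D/a\}$.
\end{itemize}
By Lemma \ref{partitions}(b), applied to each $V_i$, at least half of the edges satisfy (iv). So it is enough to show that each of (i)--(iii) fails for at most $|E|/10$ edges.

\smallskip
(i): For $s\leq R$ and a power of two $J\in[1,b]$, let
\[ E_{s,J}=\{e\in E:J\leq J_s(e)<2J\}. \]
There are at most $Rm$ such classes. Those with fewer than $|E|/(10Rm)$ elements cover at most $|E|/10$ edges altogether. Consider any other class. There are at least $|E_{s,J}|/(2J)\gtrsim|E|/J$ pairs $(i,B)\in I\times\pi_s$ with $|V_i\cap B|\geq J$. As $\pi_s$ has $a$ blocks, some block $B$ occurs in $\gtrsim q^t/J$ of these pairs. Fact \ref{Kh}, applied to $T$ and $B$, together with \eqref{Ynorm} and \eqref{Xnorm}, gives $\lambda J^{1/2}\psi(q^t/J)\lesssim1$. This is the inequality in (i) for this $s$ and all $e\in E_{s,J}$.

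\smallskip
(ii): Fix $i$ and neighbouring indices $s,s'$. For $B\in\pi_s$, the partition $\pi_{s'}$ cuts $V_i\cap B$ into at most two pieces. If $j\in V_i\cap B$ and $(i,j)$ violates the inequality, then $j$ lies in a piece of size less than $|V_i\cap B|/(40R)$. Summing over $B$, there are at most $D/(20R)$ such points $j$. There are fewer than $2R$ ordered pairs $(s,s')$, which gives the required bound.

\smallskip
(iii): Fix $i$ and let $F=\{j\in V_i:J^*(i,j)<\mu D/10\}$. Every block meets $F$ in fewer than $\mu D/10$ points. By \eqref{Ynorm},
\[ 1\geq\|Se_i\|_Y\geq\mu\|\chi_F\|_Y\geq10|F|/D. \]
This proves the claim.

\smallskip
Fix such an edge, and put $\rho_s=t-\log_qJ_s(e)$ and $r=\min_s\rho_s\in[t-\kappa,t]$. Property (i) is (T) for $\rho=\rho_s$. By (ii), consecutive numbers $\rho_s$ differ by $O(\log_qm)$, and by (iv),
\[ \max_s\rho_s\succeq t-\max\{0,\sigma-\nu\}=\tau. \]
So every point of $[r,\tau]$ is within $O(\log_qm)$ of some $\rho_s$. Since $g$ is Lipschitz, (T) follows.

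Next apply Lemma \ref{sample} with $K=b$. As $t+\nu-\kappa=\alpha+\sigma-\kappa$, we have $k=q^\beta$ and $\max\{1,D/b\}=q^{\alpha+\sigma-\kappa-\beta}$. Therefore
\[ \log_q(1/\mu)\succeq\frac{\alpha+\sigma-\kappa}2-g(\beta). \]
Substituting this and (T) into $\Gamma=\alpha+\sigma-\log_q(1/\lambda)-\log_q(1/\mu)$ gives (A).

Finally, (iii) says that $\log_q(1/\mu)\succeq\sigma-(t-r)$, and (T) at $\rho=r$ says that $\log_q(1/\lambda)\succeq(t-r)/2+h(r)$. These two inequalities give (B).
\end{proof}

By (A), we beat $\sqrt n$ whenever $[r,\tau]$ contains a point at which $g$ exceeds $g(\beta)$ by a fixed amount. The staircases below are chosen so that (B) takes over when there is no such point.

\section{Climbing the staircases}\label{stairs}

\subsection{Three steps: the Banach--Mazur distance}
We begin with the easier theorem. Let
\[ \kappa=16,\qquad\nu=27,\qquad \mc C=\{(21,21),(32,26),(42,30)\}. \]
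Then $n=q^{43}$, and $h$ and $g$ are affine between the following points:
\[
\begin{array}{c|cccccccc}
\rho&16&21&27&32&34&38&42&43\\\hline
h&16&21&21&26&26&26&30&30\\
g&8&10.5&7.5&10&9&7&9&8.5
\end{array}
\]

\begin{prop}\label{three}
Every pattern with $|I|\gtrsim n$ satisfies $\Gamma\preceq21$.
\end{prop}

\begin{proof}
Add $43-\alpha=O(\log_qm)$ to each of $\alpha,t,r,\tau,\beta$. Since $g$ and $h$ are Lipschitz, (A) and (B) remain valid. So we may assume that $\alpha=43$, $t=\sigma+16\geq16$, and $\beta=\min\{43,t+11\}$. By (A), it suffices to find $\rho\in[r,\tau]$ with $g(\rho)\geq g(\beta)+1/2$.

\smallskip
\textbf{Case 1.} $t\leq34$. Here $\rho=t$ works. On $[16,31]$ we have $g(t)=g(t+11)+1/2$. On $[31,32]$ we have $g(t)\geq9.5$ and $g(\beta)\leq9$. On $[32,34]$ we have $g(t)\geq9$ and $g(\beta)=8.5$.

\smallskip
\textbf{Case 2.} $t>34$. Now $g(\beta)=8.5$, so we are done if $[r,\tau]$ contains $34$ or $42$. Otherwise there are two possibilities. If $34<r\leq t<42$, then (B) gives $\Gamma\preceq43+4-26=21$. If $r>42$, then (B) and $t-r\leq16$ give $\Gamma\preceq43+8-30=21$.
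\end{proof}

\begin{proof}[Proof of Theorem \ref{BM}]
It is enough to treat large dimensions $n_0$. Choose $q$ with $n_0\leq n=q^{43}\leq2^{43}n_0$, and let $X_0\subseteq X$ and $Y_0\subseteq Y$ be spanned by a set $I_0$ of $n_0$ coordinates. Their bases are $1$-symmetric and $1$-unconditional, respectively.

Put $\gamma=1/d(X_0,Y_0)\geq1/n$. Take an optimal isomorphism and its inverse, extend them by zero on the other coordinates, and normalize them. We obtain norm-one operators $S$ and $T$ with $(TS)_{ii}=\gamma$ for $i\in I_0$. Lemma \ref{pattern} and Proposition \ref{three} give
\[ \gamma n\lesssim\lambda\mu|E|\lesssim q^{21}. \]
Hence $d(X_0,Y_0)\gtrsim q^{22}=n^{22/43}$.
\end{proof}

\subsection{Five steps: the weak distance}
For the weak distance we have to handle patterns with any number of rows. Let
\[ \kappa=34,\qquad\nu=49,\qquad \mc C=\{(41,41),(56,48),(71,55),(78,58),(81,59)\}. \]
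Then $n=q^{83}$ and $h(\rho)=\rho$ for $\rho\leq41$. The remaining break points are:
\[
\begin{array}{c|cccccccccc}
\rho&41&49&56&64&71&75&78&80&81&83\\\hline
h&41&41&48&48&55&55&58&58&59&59\\
g&20.5&16.5&20&16&19.5&17.5&19&18&18.5&17.5
\end{array}
\]
Call $41,56,71,78,81$ the \emph{corners}. For a corner $z$ let $z'$ be the next one, with the convention $81'=82$. The following can be read off the table.

\begin{fact}\label{table}
The functions $g$ and $h$ satisfy:
\begin{itemize}\setlength\itemsep{0.1cm}
\item[(a)] $g(\rho)=g(\rho+15)+1/2$ for $34\leq\rho\leq60$.
\item[(b)] If $z$ is a corner and $z+1\leq\rho\leq83$, then $g(z)\geq g(\rho)+1/2$.
\item[(c)] If $z$ is a corner, then $h(z)\geq z'-23$.
\end{itemize}
\end{fact}

Small patterns need a separate argument. It uses the fact that the norm of $X$ is the $\ell_1$-norm on any $q^{41}$ coordinates.

\begin{lem}\label{small}
If $\alpha\leq48$ or $t\leq40$, then $\Gamma\preceq41$.
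\end{lem}

\begin{proof}
For $H\subseteq I$ put $\deg_H(j)=|\{i\in H:j\in V_i\}|$. If $|H|\leq q^{41}$, then $\|\chi_H\|_{X^*}\leq1$. So Fact \ref{Kh}, applied to $T^*$, gives
\begin{equation}\label{columns}
\lambda\sum_{j\in B}\deg_H(j)^{1/2}\leq\sqrt2\qquad(B\in\mc F,\ |H|\leq q^{41}).
\end{equation}
Call a block \emph{crowded} if it meets $V_i$ for more than $q^{41}$ indices $i\in I$. By Fact \ref{Kh} for $T$,
\begin{equation}\label{crowded}
1/\lambda\gtrsim q^{41}\quad\text{if there is a crowded block.}
\end{equation}

\smallskip
\textbf{Case 1.} $\alpha\leq49$ and no block is crowded.

Let $v(j)=\deg_I(j)^{1/2}$. For each block $B$, apply \eqref{columns} to $H=\{i\in I:V_i\cap B\neq\emptyset\}$. This gives $\lambda\|v\|_{Y^*}\leq\sqrt2$. Fact \ref{Kh}, applied to $S$ and $I$, gives $\mu\|v\|_Y\leq\sqrt2\,\psi(|I|)\leq\sqrt2\,q^{41}$. Hence
\[ \lambda\mu|E|=\lambda\mu\langle v,v\rangle\leq2q^{41}. \]

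\smallskip
\textbf{Case 2.} $\alpha\leq48$ and some block is crowded.

For $i\in I$ we have $1\geq\|Se_i\|_Y\geq\mu D/b$ by \eqref{Ynorm}. Together with \eqref{crowded}, this yields $\Gamma\preceq\alpha+34-41\leq41$.

\smallskip
\textbf{Case 3.} Neither of the above holds.

Then $\alpha>48$, $t\leq40$, and either $\alpha>49$ or some block is crowded. Put
\[ K=\max\Big\{\max_{B\in\mc F}|V\cap B|,\ q^t,\ D\Big\}\in[1,n]. \]
We check that each of the three terms is $\lesssim1/\lambda$. Given a block $B$, choose for each $j\in V\cap B$ one index $i$ with $j\in V_i$. These indices form a set $H$ of size at most $b\leq q^{41}$, and \eqref{columns} gives $\lambda|V\cap B|\leq\sqrt2$. Next, $\tau=t$, so (T) at $\rho=t$ gives $q^t\lesssim1/\lambda$. Finally, $\sigma=t+49-\alpha$. If $\alpha>49$, then $D\leq q^t$. Otherwise $D\leq q^{41}$ and \eqref{crowded} applies.

Now use Lemma \ref{sample} with this $K$. Since $K\geq D$ and $K\geq q^t$, we have $k=|E|/K\leq a=q^{49}$, and so $\psi(k)\leq q^{41}$. Consequently,
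\[ \frac1\mu\gtrsim\frac{|E|}{Kq^{41}}\gtrsim\frac{\lambda|E|}{q^{41}}.\qedhere \]
\end{proof}

\begin{prop}\label{five}
Every pattern satisfies $\Gamma\preceq41$.
\end{prop}

\begin{proof}
By Lemma \ref{small} we may assume that $48<\alpha\leq83$ and $t>40$. Then $\beta=\min\{\alpha,t+15\}>48$. By (A), we are done as soon as some $\rho\in\{r\}\cup[r,\tau]$ satisfies $g(\rho)\geq g(\beta)+1/2$. Call such a point \emph{good}.

If $\beta=t+15$ and $t\leq60$, then $\tau=t$ is good by Fact \ref{table}(a). So we may assume that
\[ \beta=\alpha\quad\text{or}\quad t>60.\tag{$\ast$} \]
If $t<41$, then $\tau=t$ and $48<\beta\leq t+15<56$. As $g$ is convex on $[41,56]$,
\[ g(\beta)\leq\max\{g(48),g(t+15)\}=\max\{17,\,g(t)-1/2\}=g(t)-1/2, \]
and again $t$ is good.

We are left with $\tau\geq41$. Let $z$ be the largest corner such that $z\leq\tau$ and $z+1\leq\beta$; the corner $41$ qualifies. If $r\leq z$, then $z$ is good by Fact \ref{table}(b). So assume that $r>z$, and hence $h(r)\geq h(z)$. If $\alpha\leq z'+1$, then (B), the bound $t-r\leq34$, and Fact \ref{table}(c) give
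\[ \Gamma\preceq(z'+1)+17-(z'-23)=41. \]

Now let $\alpha>z'+1$, so that $z\neq81$. By the maximality of $z$, either $\tau<z'$ or $\beta<z'+1$. In the first case $\tau=t$, and in the second $\beta=t+15$. Both lead to
\[ z<r\leq t<z'. \]

\smallskip
\textbf{Case 1.} $z=41$. Then $t<56$, so $\alpha\leq t+15<71$ by ($\ast$). Now (B) gives $\Gamma\preceq71+7.5-41<41$.

\smallskip
\textbf{Case 2.} $z\in\{71,78\}$. Then $t-r<7$, and (B) gives $\Gamma\preceq83+3.5-55<41$.

\smallskip
\textbf{Case 3.} $z=56$. Here $h(r)\geq48$, so (B) suffices unless
\[ \alpha+\frac{t-r}2>89. \]
Assume this inequality. Since $\alpha\leq83$ and $56<r\leq t<71$, it forces $t-r>12$ and $\alpha>81$. Thus $r<59$, $t>68$, and $\beta=\alpha$. It also gives $\alpha-r/2>53.5$, whence $(\alpha-r)/2>53.5-\alpha/2\geq12$. Therefore
\[ g(r)-g(\beta)=\Big(48-\frac r2\Big)-\Big(59-\frac\alpha2\Big)>1, \]
and $r$ is good.
\end{proof}

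\begin{proof}[Proof of Theorem \ref{weak}]
First let $n=q^{83}$ and $\|S\|=\|T\|=1$. Put $\gamma_i=\sum_j|T_{ij}S_{ji}|\leq n$. We show that $\sum_i\gamma_i\lesssim q^{41}$, and for this we may assume that the sum is at least $2$.

The indices with $\gamma_i<1/n$ contribute at most $1$. Splitting the others dyadically, we find $\gamma\geq1/n$ and a set $I_0$ such that $\gamma_i\geq\gamma$ on $I_0$ and $\gamma|I_0|\gtrsim\sum_i\gamma_i$. By Lemma \ref{pattern} and Proposition \ref{five},
\[ |\tr(TS)|\leq\sum_i\gamma_i\lesssim\gamma|I_0|\lesssim\lambda\mu|E|\lesssim q^{41}=n^{41/83}. \]

For an arbitrary large dimension $n_0$, choose $q$ with $n_0\leq q^{83}\leq2^{83}n_0$ and restrict both spaces to $n_0$ coordinates. The restrictions are $1$-complemented, so they inherit the trace inequality. Small dimensions are covered by increasing $C$.
\end{proof}

\begin{rem}
The obstruction in Theorem \ref{weak} survives passing to large complemented subspaces. If $X_1\subseteq X$ and $Y_1\subseteq Y$ are $k$-dimensional and $L$-complemented, then composing an isomorphism and its inverse with the two projections shows that
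\[ d(X_1,Y_1)\geq\frac{k}{CL^2\,n^{41/83}(\log n)^C}. \]
\end{rem}

\section{Further questions}\label{questions}

Our results show that the largest distance between a symmetric and an unconditional space exceeds $\sqrt n$ by a power of $n$, but they do not identify this power.

\begin{que}
What is the largest order of $d(X,Y)$ when $X$ has a $1$-symmetric basis and $Y$ has a $1$-unconditional one? Is it smaller than for two spaces with $1$-unconditional bases?
\end{que}

The two additional steps of the second staircase are there to deal with operators living on few coordinates of $X$, and they lower the exponent.

\begin{que}
Do the largest weak distance and the largest Banach--Mazur distance between $n$-dimensional spaces with $1$-unconditional bases have the same exponent?
\end{que}

Our partitions are random, and they account for part of the logarithmic loss.

\begin{que}
Can the partitions in Lemma \ref{partitions} be given explicitly, if $R$ and the constant $16$ are allowed to be fixed powers of $\log n$? Can the logarithmic factors be removed from Theorems \ref{weak} and \ref{BM}?
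\end{que}

\end{document}
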